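\documentclass[reqno,12pt]{amsart}
\numberwithin{equation}{section}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{rem}[thm]{Remark}

\newcommand\bZ{{\mathbb Z}}
\newcommand\bE{{\mathbb E}}
\newcommand\cD{{\mathcal D}}
\newcommand\cI{{\mathcal I}}
\newcommand\cN{{\mathcal N}}
\newcommand\cT{{\mathcal T}}
\newcommand\La{\Lambda}
\newcommand\si{\sigma}
\newcommand\tmix{t_{\rm mix}}
\newcommand\trel{t_{\rm rel}}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}

\begin{document}

\title[The Lifshitz law for planar Glauber dynamics]
{Planar Glauber dynamics with plus boundary:\\ The Lifshitz law}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The Glauber dynamics of the low temperature Ising model, in a square of
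side $L$ with plus boundary condition, is predicted to mix in time of
order $L^2$. We prove this up to logarithmic factors, at every
temperature below the critical one, improving on the bound
$L^{O(\log L)}$ of Lubetzky, Martinelli, Sly and Toninelli. It follows
that time correlations in the plus phase decay at least as a stretched
exponential. The proof rests on an exact lattice virial identity, which
bounds the excess energy of the evolving law by $L$ times its rate of
dissipation.
\end{abstract}

\subjclass[2020]{60K35, 82C20, 82C24, 60J27}
\keywords{Ising model, Glauber dynamics, mixing time, Lifshitz law,
dissipation, virial identity}
\maketitle

\section{Introduction}\label{sec:intro}

Below its critical temperature the planar Ising model has two pure
phases, and the way in which one of them invades the other is a basic
question about its stochastic dynamics (see \cite{M99} for background).
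Write $\si_A=\prod_{x\in A}\si_x$, and view an edge $e$ of $\bZ^2$ as a
pair of sites. For finite $D\subset\bZ^2$, the Ising measure with
boundary condition $\xi$ is
\begin{equation}\label{eq:ising}
\pi_D^\xi(\si)\propto\exp\Big(\beta\sum_{e\cap D\ne\emptyset}\si_e\Big)\,,
\qquad \si\in\{-1,1\}^{\bZ^2},\quad \si=\xi\ \text{ off } D\,.
\end{equation}
We fix $\beta>\beta_c$, where $\sinh 2\beta_c=1$. The measures $\pi_D^+$
then decrease, as $D\uparrow\bZ^2$, to the \emph{plus phase} $\pi^+$,
whose magnetization $m_*=\pi^+(\si_0)$ is positive. With $\pi_x$ the
conditional expectation given all spins but $\si_x$, the (heat-bath)
\emph{Glauber dynamics} in $D$ has the generator
\begin{equation}\label{eq:gen}
\mathcal L g=\sum_{x\in D}(\pi_x g-g)\,,
\end{equation}
which is reversible for $\pi_D^\xi$, with Dirichlet form
$\cD(g)=\sum_{x\in D}\pi_D^\xi(\Var_x g)$. Its inverse spectral gap is
denoted by $\trel(D,\xi)$. For the plus boundary condition, let $d_D(t)$
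be the largest total variation distance between the laws at time $t$ for
two initial configurations, and set
$\tmix(D)=\inf\{t:d_D(t)\le 1/4\}$. Our main interest is in the square
$\La=\La_L=\{1,\ldots,L\}^2$, for which we abbreviate $\pi=\pi^+_\La$.

With free boundary, the dynamics in $\La$ needs a time exponential in $L$
to pass from one phase to the other \cite{M94,CGMS}. A plus boundary
should remove this bottleneck. According to Lifshitz \cite{Lif}, a
droplet of the minus phase then shrinks by curvature and disappears in
time of order $L^2$, which is thus the conjectured order of $\tmix(\La)$.
At zero temperature this \emph{Lifshitz law} is a theorem
\cite{CSS,FSS,CMST}, and the limiting motion of the droplet is known
\cite{LST}. Polynomial bounds also hold for the solid-on-solid
approximation of a single interface \cite{MS}.

At a fixed positive temperature, even a polynomial bound has been a
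long-standing problem. For large $\beta$, Martinelli \cite{M94} obtained
the upper bound $\exp(L^{1/2+\epsilon})$, which Martinelli and Toninelli
\cite{MT} reduced to $\exp(L^\epsilon)$. The best upper bound we know of
is $L^{C\log L}$, proved for all $\beta>\beta_c$ by Lubetzky, Martinelli,
Sly and Toninelli \cite{LMST}. Their recursion loses a polynomial factor
at each of about $\log L$ scales. In the other direction, Bodineau and
Martinelli \cite{BM} showed that, up to logarithms, the relaxation time
is at least $L$ and the inverse logarithmic Sobolev constant is at least
$L^2$.

We prove that the mixing time is polynomial, with the exponent predicted
by Lifshitz. Hereafter $\mu_t$ is the law at time $t$ of the dynamics in
$\La$, with plus boundary, started with all spins minus, and for any law
$\mu$ of the spins in $\La$,
\begin{equation}\label{eq:M}
M(\mu):=\sum_{x\in\La}\big[\pi(\si_x)-\mu(\si_x)\big]\,.
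\end{equation}

\begin{thm}\label{thm:main}
For each $\beta>\beta_c$ there is a finite $C$ such that for all
$L\ge2$, $t\ge0$ and $D\subset\La_L$,
\begin{align}
M(\mu_t)&\le 2L^2e^{-t/(CL^2)}+L^{-10}\,,\label{eq:droplet}\\
d_D(t)&\le L\,e^{-t/(CL^2)}\,.\label{eq:tv}
\end{align}
Moreover,
\begin{equation}\label{eq:lifshitz}
\frac{L^2}{C(\log L)^5}\le\tmix(\La_L)\le CL^2\log L\,.
\end{equation}
\end{thm}

By \eqref{eq:droplet}, the droplet loses all but a fraction $\epsilon$ of
its volume in time $O(L^2\log(1/\epsilon))$, with no logarithmic
correction in $L$. As another consequence, the dynamics on all of $\bZ^2$,
started either with all spins plus or from $\pi^+$, satisfies
\begin{equation}\label{eq:auto}
0\le \bE_+[\si_0(t)]-m_*\le Ce^{-ct^{1/3}}\,,\qquad
\big|\Cov_{\pi^+}\big(\si_0(0),\si_0(t)\big)\big|\le Ce^{-ct^{1/3}}\,.
\end{equation}

\begin{rem}
The bound of \cite{LMST} for this covariance is
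$\exp(-ce^{c\sqrt{\log t}})$, while Huse and Fisher \cite{HF} predict
$\exp(-c\sqrt t)$. We do not reach that exponent, nor do we remove the
logarithms in \eqref{eq:lifshitz}. Likewise, \eqref{eq:tv} gives
$\trel(\La,+)\le CL^2$, whereas the expected order is $L$.
\end{rem}

Our strategy comes from the work of Dembo, Jara and Olla \cite{DJO} on
the infinite Atlas process. They avoid estimating the spectral gap of a
large system. Instead, they bound its Dirichlet form at time $t$ by the
initial entropy divided by $t$, deduce that the law is nearly in
equilibrium in small windows, and reach other initial conditions by
monotone comparison. In our setting, the density $f_t$ of an evolving law
with respect to $\pi$ satisfies
\begin{equation}\label{eq:entropy}
\pi(f_t\log f_t)+4\int_0^t\cD(\sqrt{f_s})\,ds\le\pi(f_0\log f_0)\,.
\end{equation}
We measure the dissipation of a law $\mu=f\pi$ by
\begin{equation}\label{eq:J}
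j_x(\mu):=\pi|f-\pi_xf|\,,\qquad J(\mu):=\sum_{x\in\La}j_x(\mu)\,.
\end{equation}
By Cauchy--Schwarz, $J(\mu)\le 2L\,\cD(\sqrt f)^{1/2}$, so
\eqref{eq:entropy} makes $J$ as small as any power of $L$ within a
polynomial time. Along $\mu_t$ there is a sharper budget, since $J(\mu_t)$
is exactly the rate at which $M(\mu_t)$ decreases.

The difficulty is that local equilibrium does not identify the law. In a
small window the boundary of a large droplet looks like a straight
interface in equilibrium. The following estimate detects the droplet by
adding up the local equilibrium equations against the vector field of
dilations. We write $\preceq$ for stochastic domination.

\begin{prop}\label{prop:virial}
For each $\beta>\beta_c$ there is a finite $C$ such that for all $L\ge2$
and $\mu\preceq\pi$,
\begin{equation}\label{eq:virial}
\sum_e\big[\pi(\si_e)-\mu(\si_e)\big]\le CL\,J(\mu)\,.
\end{equation}
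\end{prop}

The left side of \eqref{eq:virial} is the excess energy of $\mu$, a proxy
for the perimeter of the droplet. An inequality of Lebowitz \cite{Leb},
applied in windows of logarithmic size, turns it into a bound on the area
$M(\mu)$. This already gives polynomial mixing.

\begin{cor}\label{cor:poly}
For each $\beta>\beta_c$ there is a finite $C$ such that
$\trel(D,+)\le\tmix(D)\le L^C$ for all $L\ge2$ and $D\subset\La_L$.
\end{cor}

\begin{rem}
The proof of Proposition \ref{prop:virial} is an elementary computation
with single-site identities of Callen's type \cite{Cal}, but it is
special to the planar nearest neighbor model. The identities we use encode
the linear relations of the Kadanoff--Ceva fermions \cite{KC}, and the
local conservation laws that come with them (cf.\ \cite{Suz}, and
\cite{CGS} for a lattice stress tensor at criticality). Testing such laws
against dilations is the device of Pohozaev \cite{Poh}. Summing
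Lebowitz's inequality along a row is due to Lebowitz and Pfister
\cite{LP}, and the monotonicity of the density of $\mu_t$ is a basic tool
in \cite{PW}. Our lower bound combines \eqref{eq:entropy} with a
coarse-grained test function as in \cite{BM}, in the spirit of the
coarsening bounds of \cite{KO}.
\end{rem}

Section \ref{sec:energy} contains the proofs of Proposition
\ref{prop:virial} and Corollary \ref{cor:poly}. In Section
\ref{sec:sharp} we use the corollary on logarithmic scales to sharpen the
local equilibrium estimate, and obtain Theorem \ref{thm:main} and
\eqref{eq:auto}.

\section{Energy control in a square: Proposition \ref{prop:virial} and
Corollary \ref{cor:poly}}\label{sec:energy}

Throughout, $c$ and $C$ are positive constants that depend only on
$\beta$ and may change from line to line. Distances and diameters are in
the supremum norm, and $B_n(z)$ is the set of sites within distance $n$
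of $z$. Given $\mu$, we set
\[
\delta(g):=\pi(g)-\mu(g)\,.
\]

Let $\theta=\coth2\beta$, so that $\beta>\beta_c$ amounts to
$1<\theta<\sqrt2$. If $h_x$ is the sum of the four spins adjacent to $x$,
then $\pi_x\si_x=\tanh(\beta h_x)$, where
\begin{equation}\label{eq:tanh}
\tanh2\beta=\frac1\theta\,,\qquad\tanh4\beta=\frac{2\theta}{1+\theta^2}\,.
\end{equation}
Let $u$ range over the four unit vectors of $\bZ^2$, with $u^\perp$ the
rotation of $u$ by a right angle. Let $v$ range over the four vectors
$(\pm1,\pm1)$, each written as a sum $v=v'+v''$ of two unit vectors.
Define
\begin{align}
V_x^u&:=\si_{x+u}\big(2\theta\si_x-\si_{x+u^\perp}-\si_{x-u^\perp}\big)\,,
\label{eq:V}\\
U_x^v&:=\si_{x+v}\Big(\theta h_x-\si_x\big[2\theta^2
+\si_{x+v'}\si_{x-v''}+\si_{x+v''}\si_{x-v'}\big]\Big)\,.\label{eq:U}
\end{align}
Finally, with $\bar x=x-(\frac{L+1}2,\frac{L+1}2)$ the position of $x$
relative to the center of $\La$, put
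\begin{equation}\label{eq:psi}
\psi_x:=\theta^2\sum_u(\bar x\cdot u)\,V_x^u
-\sum_v\Big(\bar x\cdot v+\frac12\Big)U_x^v\,,\qquad x\in\bZ^2\,.
\end{equation}

\begin{proof}[Proof of Proposition \ref{prop:virial}]
We establish three properties of $\{\psi_x\}$. The first is
\begin{equation}\label{eq:centered}
\pi_x\psi_x=0\,,\qquad x\in\La\,.
\end{equation}
Indeed, $V_x^u-V_x^{-u}$ vanishes unless $\si_{x+u}\ne\si_{x-u}$. In that
case $h_x=\si_{x+u^\perp}+\si_{x-u^\perp}\in\{0,\pm2\}$, so
$2\theta\,\pi_x\si_x=h_x$ by \eqref{eq:tanh}. Thus
$\pi_x(V_x^u-V_x^{-u})=0$, which takes care of the first sum in
\eqref{eq:psi}. The square bracket in \eqref{eq:U} equals $2\theta^2+2$
if $|h_x|=4$, and $2\theta^2$ if $|h_x|=2$. By \eqref{eq:tanh}, its
product with $\tanh(\beta h_x)$ is $\theta h_x$ in both cases, and
trivially so if $h_x=0$. Hence $\pi_xU_x^v=0$, and \eqref{eq:centered}
follows.

The second property is that for any $\si$ with finitely many minus spins,
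\begin{equation}\label{eq:identity}
\sum_{x\in\bZ^2}\big[\psi_x(\si)-\psi_x(+)\big]
=2\theta(2-\theta^2)\sum_e(\si_e-1)\,.
\end{equation}
Only finitely many terms are non-zero, so it suffices to compute the
total coefficient of each monomial. Consider first
$\sum_{x,u}(\bar x\cdot u)V_x^u$. The edge $\{x,x+u\}$ has coefficient
\[
2\theta\,[\bar x\cdot u-(\bar x+u)\cdot u]=-2\theta\,.
\]
A diagonal pair $\{x+v',x+v''\}$ arises from its two common neighbors $x$
and $x+v$, and has coefficient $-[\bar x\cdot v-(\bar x+v)\cdot v]=2$.

Consider next $\sum_{x,v}w(x,v)U_x^v$, where
$w(x,v)=\bar x\cdot v+\frac12$. For either ordering of $v',v''$, the
function $U_x^v$ contains
\[
\si_{x+v}\si_{x-v''}\big(\theta-\si_x\si_{x+v'}\big)\,.
\]
This expression is invariant under the involution
$(x,v',v'')\mapsto(x+v',-v',-v'')$, while $w(x+v',-v)=-w(x,v)$. All such
terms therefore cancel, and only edges and diagonal pairs remain. The pair
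$\{x,x+v\}$ has coefficient
\[
-2\theta^2\,[w(x,v)+w(x+v,-v)]=2\theta^2\,.
\]
An edge with midpoint $m$ appears once for each $v$, namely in $U_x^v$
for $x=m-v'-v''/2$, where $v''$ is the summand parallel to the edge. Its
coefficient is $\theta\sum_v(\bar m\cdot v-1)=-4\theta$. Combining these
as in \eqref{eq:psi}, the diagonal pairs cancel and each edge has
coefficient $4\theta-2\theta^3$. This proves \eqref{eq:identity}.

The third property is that, on configurations which are plus off $\La$,
\begin{equation}\label{eq:wall}
\Psi:=\sum_{x\notin\La}\big[\psi_x-\psi_x(+)\big]
\quad\text{is non-increasing in each spin.}
\end{equation}
Let $n=L+1$. Only sites on the four lines $x_i\in\{0,n\}$, $i=1,2$,
contribute to $\Psi$, and the definition of $\psi_x$ respects the
symmetries of $\La$. Consider the line $x_1=n$ and write
$s_j=\si_{(L,j)}$, so $s_j=1$ unless $1\le j\le L$. At $x=(n,j)$ we have
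$V_x^{(0,1)}=V_x^{(0,-1)}$ and
\[
V_x^{(1,0)}-V_x^{(-1,0)}=2(\theta-1)(1-s_j)\,,\qquad
U_x^v=-(\theta-1)(2\theta-1-s_j)\,\si_{x+v}\,.
\]
Consequently,
\begin{equation}\label{eq:psi-wall}
\frac{\psi_{(n,j)}}{\theta-1}=n\theta^2(1-s_j)+(2\theta-1-s_j)
\Big[n+1-\big(n-j-\tfrac12\big)s_{j+1}-\big(j-\tfrac12\big)s_{j-1}\Big].
\end{equation}
Up to an additive constant, the contribution of this line is thus
\[
(\theta-1)\Big[n\sum_{j=0}^Ls_js_{j+1}
-\big(n\theta^2+2\theta(n+1)\big)\sum_{j=1}^Ls_j\Big]\,.
\]
This is an affine function of each $s_j$, with slope at most
$-2n(\theta-1)^2$. Adding the four lines counts twice each of the four
points at which they meet, so these terms must be subtracted once. By
\eqref{eq:psi-wall}, $-\psi_{(n,n)}$ equals
$(2n-1)(\theta-1)^2\si_{(L,L)}$ up to a constant. The slope in each corner
spin of $\La$ therefore stays negative, and \eqref{eq:wall} follows.

Now let $\mu=f\pi\preceq\pi$. By \eqref{eq:wall}, $\delta(\Psi)\le0$. For
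$x\in\La$, \eqref{eq:centered} gives
\[
\delta(\psi_x)=-\pi\big((f-\pi_xf)\,\psi_x\big)
\le\|\psi_x\|_\infty\, j_x(\mu)\le CL\,j_x(\mu)\,.
\]
Applying $\delta$ to \eqref{eq:identity} and using $\theta^2<2$, we obtain
\eqref{eq:virial}.
\end{proof}

In proving Corollary \ref{cor:poly} we use the FKG and Griffiths
inequalities and the monotone coupling of the dynamics (see
\cite{FV,M99}). In particular, $\pi(\si_A)\ge m_*^{|A|}$, and for
$\nu\preceq\nu'$ the total variation distance of the marginals on a set
$B$ is at most $\frac12\sum_{x\in B}[\nu'(\si_x)-\nu(\si_x)]$. We also
need the canonical path bound (see \cite{M99,BKMP}): for any subset $D$
of a square of side $n$ and any $\xi$,
\begin{equation}\label{eq:crude}
\trel(D,\xi)\le e^{Cn}\,.
\end{equation}

A \emph{contour} is a connected component of the union of those closed
dual edges that cross an edge with $\si_e=-1$. It \emph{visits} $z$ if it
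meets the closed unit square centered at $z$. Let $\cT_n(z)$ be the event
that a path of such dual edges joins this square to a point at distance
$n+\frac12$ from $z$. This event depends only on the spins in $B_n(z)$, is
invariant under $\si\mapsto-\si$, and occurs whenever $z$ is visited by a
contour of diameter at least $2n+1$. For any finite $D$ and sites
$z_1,\ldots,z_k$ at mutual distances larger than $2n+2$,
\begin{equation}\label{eq:contour}
\pi_D^+\Big(\bigcap_{i=1}^k\cT_n(z_i)\Big)\le\big(Ce^{-cn}\big)^k\,.
\end{equation}
Indeed, in the Edwards--Sokal coupling the edges of contours are open for
the dual random-cluster measure, which is subcritical. Even with wired
boundary, the subcritical measure connects the center of a box of radius
$n$ to its boundary with probability at most $e^{-cn}$ \cite{DT}. The
domain Markov property and comparison of boundary conditions \cite{Gri}
then give \eqref{eq:contour}.

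Two sites are \emph{$*$-adjacent} if their distance is one. An
\emph{$n$-circuit around $z$} is a nearest neighbor circuit in
$B_{2n}(z)\setminus B_n(z)$ that surrounds $B_n(z)$. By planar duality,
there is no $n$-circuit of a given sign if and only if a $*$-path of the
other sign crosses this annulus, and such a path has diameter at least
$n-1$. If there is a plus $n$-circuit, then there is an outermost one, and
the event that it equals $\gamma$ does not depend on the spins in the set
$\operatorname{int}\gamma$ of sites strictly inside $\gamma$. The same
applies to the outermost circuit of constant sign, since circuits of
opposite signs are disjoint.

\begin{lem}\label{lem:static}
{\rm(a)} Suppose $\si$ has finitely many minus spins, and all contours
that visit sites of a square $B$ have diameter less than $n$. Then, for
one of the two signs, every $*$-connected subset of $B$ of that sign has
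diameter less than $n$.

{\rm(b)} For any finite $D$, the $\pi_D^+$-probability that a given site
lies in a $*$-connected minus set of diameter at least $n$ is at most
$Ce^{-cn}$. So is the probability that there is no plus $n$-circuit around
a given site.

{\rm(c)} If $D'\cap B_{2n}(z)\subset D\subset D'$, then the marginals of
$\pi_D^+$ and $\pi_{D'}^+$ on $B_n(z)$ are within $Ce^{-cn}$ in total
variation.
\end{lem}

\begin{proof}
(a) The \emph{hull} of a contour is its union with the bounded components
of its complement. Any two hulls are nested or disjoint. A contour has
even degrees, so it can be erased by flipping a set of sites in its hull.
Erasing all contours that visit $B$ makes $B$ constant. Thus, each site of
$B$ that originally had the opposite sign lies, together with its closed
unit square, in the hull of one of these contours. For a $*$-connected set
of such sites the union of the squares is connected, so it lies in a
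single hull.

(b) The minus set in question is surrounded by a contour of some diameter
$m\ge n$, which visits a site within distance $m$ of the given one. By
\eqref{eq:contour}, this has probability at most
$\sum_{m\ge n}Cm^2e^{-cm}$. The second claim follows by a union bound over
the annulus.

(c) Under $\pi_{D'}^+$, given that the outermost plus $n$-circuit around
$z$ is $\gamma$, the law inside it is
$\pi^+_{D'\cap\operatorname{int}\gamma}\succeq\pi_D^+$. By (b),
$\pi_{D'}^+(\si_x)\ge\pi_D^+(\si_x)-Ce^{-cn}$ for $x\in B_n(z)$. As
$\pi_{D'}^+\preceq\pi_D^+$, summing over $x$ completes the proof.
\end{proof}

The next lemma converts small dissipation into local equilibrium. For a
law $\mu=f\pi_D^+$, we define $j_x(\mu)$ by \eqref{eq:J} with $\pi_D^+$ in
place of $\pi$.

\begin{lem}\label{lem:local}
Let $\mu=f\pi_D^+$ and $B\subset\bZ^2$. Suppose the events $E_i$ are
disjoint, $E_i$ does not depend on the spins in $D_i\subset D\cap B$, and
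$\trel(D_i,\si)\le T$ for all $\si\in E_i$. Then, for any function $g$,
\begin{equation}\label{eq:local}
\sum_i\Big|\mu\big(g-\pi_{D_i}^\si(g)\,;\,E_i\big)\Big|
\le T\,\|g\|_\infty\sum_{x\in D\cap B}j_x(\mu)\,.
\end{equation}
\end{lem}

\begin{proof}
Let $\nu=\pi_{D_i}^\si$ with $\si\in E_i$. An indicator $\chi$ satisfies
$\nu|\chi-\nu(\chi)|=2\Var_\nu(\chi)$, and likewise under $\pi_x$. The
Poincar\'e inequality thus reads
\[
\nu|\chi-\nu(\chi)|\le T\sum_{x\in D_i}\nu|\chi-\pi_x\chi|\,.
\]
Take $\chi={\bf 1}_{\{f>s\}}$ and integrate over $s\ge0$. The integral of
the left side is at least $\nu|f-\nu(f)|$. Since $\si_x$ takes only two
values, the integral of $|\chi-\pi_x\chi|$ equals $|f-\pi_xf|$. So the
inequality holds for $f$ as well. The $i$-th term in \eqref{eq:local} is
\[
\Big|\pi_D^+\big((f-\pi_{D_i}^\si(f))\,g\,;\,E_i\big)\Big|
\le T\,\|g\|_\infty\sum_{x\in D_i}\pi_D^+\big(|f-\pi_xf|\,;\,E_i\big)\,,
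\]
and it remains to sum over $i$.
\end{proof}

We express Lebowitz's inequality through test functions. For a finite set
$A$ and an edge $e$, let
\begin{equation}\label{eq:g}
g^\pm_{A,e}(\si'):=\int(1\pm\si_A\si'_A)(\si_e-\si'_e)\,\pi(d\si)\,.
\end{equation}
These functions are bounded by $4$ and depend only on the spins in
$A\cup e$. Setting $\rho(A)=\mu(\si_A)/\pi(\si_A)$ and expanding the
product, we find that
\begin{equation}\label{eq:mu-g}
\mu(g^\pm_{A,e})=\delta(\si_e)\pm\pi(\si_A)\,\pi(\si_{A\triangle e})
\big[\rho(A)-\rho(A\triangle e)\big]\,.
\end{equation}

\begin{lem}\label{lem:leb}
If $A\cup e\subset B_n(z)$ and $D=\La\cap B_{2n}(z)$, then
$\pi_D^\xi(g^\pm_{A,e})\ge-Ce^{-cn}$ for every $\xi$ which is plus off
$\La$.
\end{lem}

\begin{proof}
We recall the argument of \cite{Leb}. Let $(\si,\si')$ have law
$\pi_D^+\otimes\pi_D^\xi$ and put $\tau_x=\si_x\si_x'$. Given $\tau$, the
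law of $\si$ is an Ising measure with plus boundary and couplings
$\beta(1+\tau_{e'})\ge0$. By Griffiths' inequality,
\[
(1\pm\si_A\si'_A)(\si_e-\si'_e)=(1\pm\tau_A)(1-\tau_e)\,\si_e
\]
has a non-negative mean. By Lemma \ref{lem:static}(c), replacing $\pi_D^+$
with $\pi$ changes this mean by at most $Ce^{-cn}$.
\end{proof}

\begin{lem}\label{lem:area}
Let $\mu\preceq\pi$. Suppose $\eta_z\ge0$ are such that
$\mu(g^\pm_{\{z\},e})\ge-\eta_z$ for both signs, all $z\in\La$ and all
$e\ni z$. Then, with $\eta=\sum_{z\in\La}\eta_z$,
\begin{equation}\label{eq:area}
\sum_e|\delta(\si_e)|+\frac{M(\mu)}L\le C\big(LJ(\mu)+\eta\big)\,.
\end{equation}
\end{lem}

\begin{proof}
For $e=\{z,y\}$ with $z\in\La$, \eqref{eq:mu-g} gives
\[
0\le m_*^2\,\big|\rho(\{z\})-\rho(\{y\})\big|\le\delta(\si_e)+\eta_z\,.
\]
Summing over the edges that meet $\La$ and applying Proposition
\ref{prop:virial}, we see that both $\sum_e|\delta(\si_e)|$ and
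$\sum_{e=\{z,y\}}|\rho(\{z\})-\rho(\{y\})|$ are at most
$C(LJ(\mu)+\eta)$. Further, $0\le\delta(\si_x)\le1-\rho(\{x\})$, while
$\rho(\{y\})=1$ off $\La$. So $\delta(\si_x)$ is at most the total
variation of $\rho$ along the row of $x$. Each row has $L$ sites, which
yields the bound on $M(\mu)$.
\end{proof}

Our claims for bounded $L$ concern finitely many irreducible chains, and
hold upon increasing $C$. We thus take $L$ large from now on, and set
\begin{equation}\label{eq:ell}
\ell:=16\lceil K\log L\rceil\,.
\end{equation}
Here $K=K(\beta)$ is so large that each error term of the form
$Ce^{-c\ell}$ below is at most $L^{-20}$ (the constants in these terms do
not depend on $K$). Let $T_\ell$ be the maximum of $\trel(D,+)$ over
$D\subset B_{2\ell}(0)$.

\begin{lem}\label{lem:mix}
Suppose that $M(\mu)\le R\,J(\mu)+L^{-10}$ for all $\mu\preceq\pi$. Then
\begin{equation}\label{eq:Mt}
M(\mu_t)\le2L^2e^{-t/R}+L^{-10}\,,\qquad t\ge0\,,
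\end{equation}
and $d_D(t)\le1/L$ for all $D\subset\La$ and
$t\ge C(R+\ell^2T_\ell)\log L$.
\end{lem}

\begin{proof}
Let $\nu_t=f_t\pi_D^+$ be the law of the dynamics in $D$ started with all
spins minus. The density $f_0$ is non-increasing, hence so is
$f_t=e^{t\mathcal L}f_0$. Consequently, $\nu_t\preceq\pi_D^+$ and
\[
\frac d{dt}\nu_t(\si_x)=\pi_D^+\big((\pi_xf_t-f_t)\,\si_x\big)=j_x(\nu_t)\,.
\]
When starting with all spins plus, the order and the sign are reversed. In
either case,
\begin{equation}\label{eq:budget}
N(t):=\sum_{z\in D}\big|\nu_t(\si_z)-\pi_D^+(\si_z)\big|
\qquad\text{satisfies}\qquad N'(t)=-\sum_{x\in D}j_x(\nu_t)\,.
\end{equation}
In particular, $\frac d{dt}M(\mu_t)=-J(\mu_t)\le-(M(\mu_t)-L^{-10})/R$.
As $M(\mu_0)\le2L^2$, this proves \eqref{eq:Mt}.

Let $t\ge t_1:=13R\log L$, so $M(\mu_t)\le2L^{-10}$. For either start,
$\nu_t\succeq\mu_t$. By Lemma \ref{lem:static}(b), the
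$\nu_t$-probability of having no plus $\ell$-circuit around $z$ is
therefore at most $2L^{-10}$. Apply Lemma \ref{lem:local} with $g=\si_z$,
the events $E_\gamma$ that $\gamma$ is the outermost such circuit, and
$D_\gamma=D\cap\operatorname{int}\gamma$. Together with Lemma
\ref{lem:static}(c), this gives
\[
\big|\nu_t(\si_z)-\pi_D^+(\si_z)\big|
\le T_\ell\sum_{x\in D\cap B_{2\ell}(z)}j_x(\nu_t)+CL^{-10}\,.
\]
Summing over $z$, we get from \eqref{eq:budget} that
$N\le-C\ell^2T_\ell N'+CL^{-8}$ on $[t_1,\infty)$. Since $N\le2L^2$, it
follows that $N(t)\le1/L$ once $t\ge t_1+C\ell^2T_\ell\log L$. By the
monotone coupling, $d_D(t)$ is at most the average of the values of $N(t)$
for the two starts.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:poly}]
Let $\mu\preceq\pi$. Apply Lemma \ref{lem:local} with $E_1$ the whole
space and $D_1=\La\cap B_{2\ell}(z)$. In view of \eqref{eq:crude} and
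Lemma \ref{lem:leb}, the hypothesis of Lemma \ref{lem:area} holds with
\[
\eta_z=L^{-20}+e^{C\ell}\sum_{x\in\La\cap B_{2\ell}(z)}j_x(\mu)\,.
\]
Hence $M(\mu)\le L^CJ(\mu)+L^{-10}$. Also $T_\ell\le L^C$ by
\eqref{eq:crude}, so Lemma \ref{lem:mix} gives $\tmix(D)\le L^C$. Finally,
$d_D(t)\ge\exp(-t/\trel(D,+))$, as seen by testing against an
eigenfunction, and so $\trel(D,+)\le\tmix(D)$.
\end{proof}

\section{Localizing at the interface: Proof of Theorem \ref{thm:main}}
\label{sec:sharp}

The large exponent in Corollary \ref{cor:poly} comes from using
\eqref{eq:crude} at scale $\ell$. Away from the interface this can now be
avoided, because the corollary gives
\begin{equation}\label{eq:Tell}
T_\ell\le(4\ell+1)^C\le L^{1/2}\,.
\end{equation}
Near the interface we use \eqref{eq:crude} in a smaller window. The error
in Lemma \ref{lem:leb} is then larger, but it is incurred only along the
interface, whose size is in turn controlled by the excess energy.

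For $z\in\La$, let $\cI_z$ be the event that there is no $\ell$-circuit of
constant sign around $z$. Given $\mu$, set
\[
\epsilon_z:=L^{-20}+L^{1/2}\sum_{x\in\La\cap B_{2\ell}(z)}j_x(\mu)\,.
\]

\begin{lem}\label{lem:pure}
Let $g$ be a function of the spins in $B_{\ell/2}(z)$ with $|g|\le4$. If
both $g$ and $\si\mapsto g(-\si)$ have zero mean under $\pi$, then
$|\mu(g\,;\,\cI_z^c)|\le C\epsilon_z$.
\end{lem}

\begin{proof}
Partition $\cI_z^c$ according to the outermost $\ell$-circuit $\gamma$ of
constant sign and to that sign, and let
$D_\gamma=\La\cap\operatorname{int}\gamma$. A minus circuit lies in $\La$,
as does its interior. So for either sign the boundary condition of
$D_\gamma$ is constant, and by spin-flip symmetry the relaxation time is
at most $T_\ell$. By the same symmetry and Lemma \ref{lem:static}(c),
$|\pi_{D_\gamma}^\pm(g)|\le Ce^{-c\ell}$. We conclude by Lemma
\ref{lem:local} and \eqref{eq:Tell}.
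\end{proof}

\begin{lem}\label{lem:sharp}
For all $\mu\preceq\pi$, we have $M(\mu)\le CL^2J(\mu)+L^{-10}$.
\end{lem}

\begin{proof}
We use two further scales. Let $r=\lfloor c_0\log L\rfloor$, with $c_0>0$
so small that $2r\le\ell$ and the bound \eqref{eq:crude} for side $4r+1$
is at most $L^{1/2}$. Let $k=\lceil K'\log\ell\rceil$, with $K'$ a large
constant to be chosen. Then $k\le r$ for large $L$, and
$e^{Ck^2}=L^{o(1)}$.

Fix $z\in\La$ and $A\cup e\subset B_k(z)$. The event $\cI_z$ does not
depend on the spins in $B_{2r}(z)$. Hence, by Lemmas \ref{lem:local} and
\ref{lem:leb},
\[
\mu(g^\pm_{A,e}\,;\,\cI_z)\ge-Ce^{-cr}\mu(\cI_z)-4\epsilon_z\,.
\]
The right side of \eqref{eq:mu-g} vanishes for $\mu=\pi$. It also vanishes
for the image of $\pi$ under $\si\mapsto-\si$, since $|A|$ and
$|A\triangle e|$ have the same parity. So Lemma \ref{lem:pure} applies to
$g^\pm_{A,e}$. Adding the two estimates, we find $a>0$ and $C_0\ge1$ such
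that
\begin{equation}\label{eq:eta}
\mu(g^\pm_{A,e})\ge-\eta_z\,,\qquad
\eta_z:=C_0\big(L^{-a}\mu(\cI_z)+\epsilon_z\big)\,.
\end{equation}
In particular, \eqref{eq:area} holds with these $\eta_z$. It remains to
bound $I:=\sum_{z\in\La}\mu(\cI_z)$.

If $A\subset B_k(z)$ has even size, then it is the symmetric difference of
some of the edges of a spanning tree of $B_k(z)$. Add these edges one at a
time, starting from $\rho(\emptyset)=1$. By \eqref{eq:mu-g} and
\eqref{eq:eta},
\[
|\delta(\si_A)|\le|1-\rho(A)|\le m_*^{-2|B_k(z)|}
\sum_{e\subset B_k(z)}\big(|\delta(\si_e)|+\eta_z\big)\,.
\]
The function $g_z:={\bf 1}_{\cT_k(z)}-\pi(\cT_k(z))$ is invariant under
$\si\mapsto-\si$, so it is a linear combination of such $\si_A$, with
coefficients of absolute value at most one. Therefore,
\begin{equation}\label{eq:even}
|\mu(g_z)|=|\delta(g_z)|\le e^{Ck^2}
\Big(\eta_z+\sum_{e\subset B_k(z)}|\delta(\si_e)|\Big)\,.
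\end{equation}
Apply Lemma \ref{lem:pure} to $g_z$ and to the centered indicator of
$\cT_{\ell/4}(z)\subset\cT_k(z)$. Using also \eqref{eq:contour}, we get
\begin{align}
\mu(\cT_{\ell/4}(z))
&\le\mu\big(\cT_{\ell/4}(z)\cap\cI_z^c\big)+\mu\big(\cT_k(z)\cap\cI_z\big)
\nonumber\\
&\le C\epsilon_z+\pi(\cT_k(z))\,\mu(\cI_z)+\mu(g_z\,;\,\cI_z)\nonumber\\
&\le C\epsilon_z+Ce^{-ck}\mu(\cI_z)+|\mu(g_z)|\,.\label{eq:T-bound}
\end{align}

On $\cI_z$, the annulus is crossed by $*$-paths of both signs. By Lemma
\ref{lem:static}(a), a contour of diameter at least $\ell-1$ then visits a
site of $B_{2\ell}(z)$. Every point of a contour belongs to the unit
square of some minus site, so $\cT_{\ell/4}(y)$ occurs for some
$y\in\La\cap B_{2\ell+1}(z)$. Summing over $z$ and using
\eqref{eq:T-bound}, \eqref{eq:even} and \eqref{eq:area}, we arrive at
\[
I\le C\ell^2\sum_{y\in\La}\mu(\cT_{\ell/4}(y))
\le C\ell^2e^{-ck}\,I+L^{o(1)}\big(LJ(\mu)+\eta\big)\,,
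\]
uniformly in $\mu$. Choose $K'$ so that $C\ell^2e^{-ck}\le1/2$. Then
$I\le L^{o(1)}(LJ(\mu)+\eta)$, and summing the definition of $\eta_z$
gives
\[
\eta\le L^{-a+o(1)}\big(LJ(\mu)+\eta\big)
+C\ell^2L^{1/2}J(\mu)+CL^{-18}\,.
\]
For large $L$ it follows that $\eta\le LJ(\mu)+CL^{-18}$. Inserting this
in \eqref{eq:area} proves the lemma.
\end{proof}

For the lower bound we start from a law whose entropy is only of order
$L$. By \eqref{eq:entropy}, this limits the speed of the interface.

\begin{lem}\label{lem:lower}
We have $\tmix(\La)\ge cL^2\ell^{-5}$.
\end{lem}

\begin{proof}
Let $\nu_t=f_t\pi$ be the law of the dynamics with plus boundary, when the
initial spins in $\La$ have law $\pi_\La^-$. The two boundary conditions
have the same partition function and differ along $4L$ edges, so
$f_0\le e^{8\beta L}$. By \eqref{eq:entropy}, for all $t$,
\begin{equation}\label{eq:surface}
\pi(f_t\log f_t)+4\int_0^t\cD(\sqrt{f_s})\,ds\le8\beta L\,.
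\end{equation}
Let $G$ be the set of $z\in5\ell\,\bZ^2$ with $B_{2\ell}(z)\subset\La$, so
$|G|\ge cL^2\ell^{-2}$. Let $F(\si)$ count the $z\in G$ around which there
is a plus $\ell$-circuit. By Lemma \ref{lem:static}(b) and spin-flip
symmetry, $\pi(F)=(1-o(1))|G|$ and $\nu_0(F)=o(|G|)$. Hence,
\begin{equation}\label{eq:move}
\nu_t(F)-\nu_0(F)\ge|G|/2\qquad\text{at }\ t=\tmix(\La)\,.
\end{equation}

Call $z\in G$ \emph{bad} if $\cT_{\ell/16}(y)$ occurs for some
$y\in B_{2\ell}(z)$, and let $\cN$ be the number of bad points. By
\eqref{eq:contour}, there is $b>0$, independent of $K$, such that any $m$
given points of $G$ are all bad with $\pi$-probability at most
$e^{-2b\ell m}$. Thus
$\pi(e^{b\ell\cN})\le(1+e^{-b\ell})^{L^2}\le2$. The entropy inequality and
\eqref{eq:surface} then give $\nu_t(\cN)\le CL/\ell$ for all $t$.

If $z$ is not bad, then by Lemma \ref{lem:static}(a) there is a sign all
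of whose $*$-connected sets in $B_{2\ell}(z)$ have diameter less than
$\ell/4$. After one flip their diameters are still less than $\ell-1$. So,
both before and after the flip, there is a plus $\ell$-circuit around $z$
if this sign is minus, and there is none if it is plus. Writing
$\nabla_xF$ for the change of $F$ when $\si_x$ is flipped, we deduce that
$\sum_x|\nabla_xF|^2\le C\ell^2\cN$.

Factoring the increments of $f=(\sqrt f)^2$ gives
$|\Cov_x(f,F)|\le|\nabla_xF|\,(\pi_xf\cdot\Var_x\sqrt f)^{1/2}$. Hence, by
Cauchy--Schwarz,
\begin{align*}
\frac d{dt}\nu_t(F)=-\sum_{x\in\La}\pi\big(\Cov_x(f_t,F)\big)
&\le\cD(\sqrt{f_t})^{1/2}\,\nu_t\Big(\sum_x|\nabla_xF|^2\Big)^{1/2}\\
&\le C\big(\ell L\,\cD(\sqrt{f_t})\big)^{1/2}\,.
\end{align*}
Integrating and using \eqref{eq:surface} once more, we get
$\nu_t(F)-\nu_0(F)\le CL\sqrt{\ell t}$. Comparing with \eqref{eq:move}
completes the proof.
\end{proof}

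\begin{proof}[Proof of Theorem \ref{thm:main}]
By Lemma \ref{lem:sharp}, we may apply Lemma \ref{lem:mix} with $R=CL^2$.
This gives \eqref{eq:droplet}. In view of \eqref{eq:Tell}, it also gives
$d_D(t_0)\le1/L$ for $t_0=CL^2\log L$ and all $D\subset\La$. Since $d_D$
is sub-multiplicative, $d_D(t)\le L^{-\lfloor t/t_0\rfloor}$, which
implies \eqref{eq:tv} and the upper bound in \eqref{eq:lifshitz}. The
lower bound is Lemma \ref{lem:lower}.
\end{proof}

\begin{proof}[Proof of \eqref{eq:auto}]
Put $\varphi_t(\si)=\bE_\si[\si_0(t)]-m_*$. This function is
non-decreasing and has zero mean under $\pi^+$, so $\varphi_t(+)\ge0$.
Freezing the spins outside $B_n(0)$ at plus can only increase
$\varphi_t(+)$. By Lemma \ref{lem:static}(c),
$\pi^+_{B_n(0)}(\si_0)\le m_*+Ce^{-cn}$, and so \eqref{eq:tv} yields
\[
\varphi_t(+)\le Ce^{-cn}+Cn\,e^{-ct/n^2}\,.
\]
Taking $n=\lceil t^{1/3}\rceil$ gives the first claim. The covariance
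equals $\pi^+(\si_0\varphi_t)$, whose absolute value is at most
$\pi^+|\varphi_t|=2\pi^+(\max\{\varphi_t,0\})\le2\varphi_t(+)$.
\end{proof}

\end{document}
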